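\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[A fibered power theorem for minimal models]{A fibered power theorem for integral points on minimal models}
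\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,D)\to B$ be a family of stable pairs with openly canonical fibers. We prove that a high fibered power dominates a pair which remains of log general type when the divisors along which all the factors degenerate are deleted from its boundary. As a consequence, the Lang--Vojta conjecture implies uniformity for all integral points on minimal models, not only for stably integral ones, and more generally for the points with any prescribed denominator. This holds in every dimension. In particular, the conjecture gives an absolute bound for the number of integral points on a minimal Weierstrass equation over $\Q$. Under Vojta's height inequality, no condition is needed at the places of bad reduction, and the bound is subexponential in the number of further places that are ignored.
\end{abstract}

\maketitle

\section{Introduction}
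\noindent Throughout, $K$ is a number field, and $S$ is a finite set of places of $K$ containing the archimedean ones.\\

Caporaso, Harris and Mazur \cite{chm} used fibered powers to deduce from Lang's conjecture a uniform bound for the number of rational points on curves of a given genus $g\ge2$. Abramovich \cite{abr} asked whether the Lang--Vojta conjecture gives such a bound for integral points on elliptic curves. Some minimality is needed, since rescaling an equation makes any finite set of points integral. He obtained a bound for the \emph{stably integral} points, those that stay integral after semistable reduction, and he observed that N\'eron models are not minimal enough for his method. The fibered power theorem of Ascher and Turchet \cite{at}, and its applications in \cite{adt}, are likewise aimed at stably integral points.

This restriction is a serious one. If an integral point of a minimal Weierstrass equation has nonsingular reduction at a single additive place, then it is not stably integral. The goal of this paper is to remove the restriction, in all dimensions. It turns out that integrality is not the real reason for uniformity: what matters is that the points have \emph{the same denominator}. For elliptic curves our results read as follows.

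\begin{theorem}\label{ell}\leavevmode
\begin{enumerate}
\item Assume the Lang--Vojta Conjecture \ref{lv}. There is a constant $N(K,S)$ with the following property. For every elliptic curve $E/K$, given by a Weierstrass equation which is minimal outside $S$, and for every ideal $\mathfrak d\subset\calO_{K,S}$, at most $N(K,S)$ points of $E(K)$ have an $x$-coordinate with denominator $\mathfrak d$. In particular, there are at most $N(K,S)$ points which are $S$-integral.
\item Assume Vojta's Conjecture \ref{vojta}, and let $\epsilon>0$. For every elliptic curve $E/K$ and every finite set of places $T$, at most
\[ C(K,\epsilon)\,(1+\epsilon)^{\#T} \]
points of $E(K)$ have nonzero reduction at all places of good reduction outside $T$.
\end{enumerate}
\end{theorem}

Lang's conjecture on integral points \cite{lang} predicts only a bound of the shape $c(K)^{\#S+\operatorname{rank}E(K)}$. Neither bound above involves the rank.

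The general statements concern \emph{admissible} families $(X,D)\to B$ (Definition \ref{adm}). These are families of stable pairs with canonical singularities away from $D$, which contain all the twists of their members. A member $(Y,\Delta)$ over $K$ has a minimal discriminant exponent $\mu_v$ at each finite place $v$, and $v$ is \emph{good} if $\mu_v=0$. A model is \emph{$k$-minimal} if its discriminant exponents are at most $k\mu_v$. Such a model assigns to each point $P\in(Y\setminus\Delta)(K)$ the exponents $d_v(P)$ of its denominator. See Definition \ref{minimal}.

\begin{theorem}\label{mainlv}
Assume Conjecture \ref{lv}. Fix an admissible family, the set $S$, and $k\ge1$. There is an integer $e>0$ with the following property. Let $(Y,\Delta)$ be a member over $K$ with a $k$-minimal model outside $S$, and let $\calP\subset(Y\setminus\Delta)(K)$ satisfy
\begin{equation}\label{comparable}
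d_v(P)\le k\big(d_v(Q)+\mu_v\big)\qquad\text{for all }P,Q\in\calP\text{ and all }v\notin S.
\end{equation}
Then $\calP$ lies on a divisor in $|e(K_Y+\Delta)|$.
\end{theorem}

Condition \eqref{comparable} holds for the $S$-integral points, for the points with any one denominator, and for the points whose denominator divides the $k$th power of the minimal discriminant. For curves of genus $g$ with $r$ punctures, the conclusion gives $\#\calP\le e(2g-2+r)$.

With the height inequality one can forget the exponents. Write $\Den(P)$ for the set of good places $v\notin S$ with $d_v(P)>0$. For a finite set $T$ of finite places put $\wt(T)=\sum_{v\in T}\log\mathrm Nv$.

\begin{theorem}\label{mainvojta}
Assume Conjecture \ref{vojta}. Fix an admissible family, the set $S$, $k\ge1$ and $0<\epsilon\le1$. There are positive integers $e$ and $C$ such that the following hold for every member $(Y,\Delta)$ over $K$ with a $k$-minimal model outside $S$, and every finite set $T$ of finite places.
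\begin{enumerate}
\item The points $P\in(Y\setminus\Delta)(K)$ with $\Den(P)\subset T$ and $\wt(\Den(P))\ge\epsilon\wt(T)$ lie on a divisor in $|e(K_Y+\Delta)|$.
\item The points with $\Den(P)\subset T$ lie on a divisor in $|e'(K_Y+\Delta)|$ for some $e'\le C(1+\epsilon)^{\#T}$.
\end{enumerate}
\end{theorem}

So a rational point of a hyperbolic curve is determined, up to uniformly bounded ambiguity, by the set of good primes in its denominator.

In the two conjectures (see \cite{vojta}), $W$ is a smooth projective variety of positive dimension over $K$, and $\Sigma$ is a simple normal crossings divisor on $W$. Both are assumed for all such $(W,\Sigma)$ and all $S$.

\begin{conj}[Lang--Vojta]\label{lv}
If $K_W+\Sigma$ is big, then the $S$-integral points on any model of $W\setminus\Sigma$ are not Zariski dense.
\end{conj}

\begin{conj}[Vojta]\label{vojta}
Let $H$ be a big divisor and $\eta>0$. For all $w\in W(K)$ outside a proper closed subset,
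\[ m_S(\Sigma,w)+h_{K_W}(w)\le\eta\,h_H(w)+O(1). \]
\end{conj}

Here $m_S$ is the proximity function. The second conjecture implies the first. Proofs of Vojta's conjecture were announced in December 2026; see \cite{oai} and \cite[\S1.4]{turcas}. We have not checked them, so we keep both conjectures as hypotheses. Our constants are not explicit, and they depend on $K$ rather than only on its degree.

\subsection{Ideas of proof}
The geometric input is unconditional. Let $V$ and $W$ be smooth projective birational models of the moduli spaces of fibers with one and with $n$ marked points, and let $q_j:W\to V$ remember the $j$th point.

\begin{theorem}[See Theorem \ref{fpt}]\label{introfpt}
There is an ample effective divisor $A\subset V$ such that, for all large $n$ and on every sufficiently high model $W$, the divisor $K_W+\Sigma$ is big. Here $\Sigma$ consists of the prime divisors which, for some $j$, lie outside $q_j^{-1}(A)$ and parametrize fibers with a marked point on $D$.
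\end{theorem}

The divisor $A$ accounts for all the ways in which a pointed fiber degenerates: the fiber becomes singular, or the point lands on $D$, or it acquires a stabilizer. The theorem says that divisors lying in all the $q_j^{-1}(A)$ are not needed in the boundary, however many of them one creates by blowing up. Deleting such a divisor costs one order of vanishing, while each of the $n$ factors contributes a fixed positive amount.

Now suppose that $n$ points have comparable denominators. At a place where one of them meets $D$, either all of them do or the fiber has bad reduction. In both cases all $n$ pointed fibers reduce into $A$. Finitely many blow-ups then separate the reduction of the $n$-tuple from $\Sigma$, and the $n$-tuple becomes an integral point of $W\setminus\Sigma$.

\subsection{Previous work}
Fibered power theorems for varieties of general type are due to Caporaso--Harris--Mazur \cite{chm}, Hassett \cite{has} and Abramovich \cite{abrfpt}. The case of stable pairs is \cite{at}, which rests on the positivity results of Kov\'acs--Patakfalvi \cite{kp} and Patakfalvi--Xu \cite{px}, as does our proof. The device of multiplying sections from many factors to obtain high vanishing is used in \cite{chm,abr,at} to descend forms to a quotient. We use it to shrink the boundary.

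Uniformity for stably integral points under Conjecture \ref{lv} was proved for elliptic curves in \cite{abr}, with uniformity in the degree of $K$ in \cite{pac}, for abelian surfaces in \cite{am}, and for curves and certain surfaces in \cite{adt}. The last paper also bounds the degree of a subvariety containing these points in any dimension, following \cite{has}. For minimal Weierstrass equations, Hindry and Silverman \cite{hs} deduced Lang's rank-dependent bound from Szpiro's conjecture, and Ih \cite{ih} studied the heights of integral points under Vojta's conjecture. For a single elliptic curve, the relation between Vojta's conjecture and points with equal denominators is discussed by Corvaja and Zannier \cite{cz}.

\subsection*{Outline}
\begin{itemize}
\item[Sec.~2] Known results on stable families, and the definition of minimal models.
\item[Sec.~3] The spaces $V$ and $W$, and an invariant relative pluricanonical form.
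\item[Sec.~4] The fibered power theorem.
\item[Sec.~5] The arithmetic consequences.
\end{itemize}

\section{Preliminaries and Notation}

\subsection{Birational geometry}
For a finitely generated extension $F/F_0$ in characteristic $0$, let $\omega_{F/F_0}$ be the top exterior power of $\Omega_{F/F_0}$. Let $F$ be a function field over $\ol K$, let $0\ne\sigma\in\omega_{F/\ol K}^{\otimes m}$, and let $E$ be a prime divisor on a normal model of $F$. If $E'$ is a prime divisor of a finite extension of $F$, lying over $E$ with ramification index $r$, then the Hurwitz formula says
\begin{equation}\label{hurwitz}
\ord_{E'}(\sigma)+m=r\big(\ord_E(\sigma)+m\big).
\end{equation}
Let $(Y,\Delta)$ be a normal projective pair with function field $F$ and with $m(K_Y+\Delta)$ Cartier. Let $\Gamma$ be the divisor of $\sigma$ as a rational section of this line bundle. Then
\begin{equation}\label{discrep}
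\ord_E(\sigma)+m=m\,a(E)+\ord_E(\Gamma),
\end{equation}
where $a(E)$ is the log discrepancy of $E$. We have $a(E)\ge0$ if the pair is log canonical. We have $a(E)\ge1$ if the center of $E$ meets an open subset of $Y\setminus\Delta$ with canonical singularities.

\subsection{Moduli of stable pairs}
A \emph{stable family} over a normal base is a flat projective morphism $f:(X,D)\to B$ such that $K_{X/B}+D$ is $\Q$-Cartier and $f$-ample, $D$ avoids the generic points and the singular codimension one points of the fibers, and the fibers are semi-log canonical. It has \emph{maximal variation} if a general fiber is isomorphic to only finitely many others. We write $X^n_B$ for the $n$th fibered power, $p_j$ for its projections, and $D_n=\sum p_j^*D$. We use the following known results.

\begin{theorem}\label{known}\leavevmode
\begin{enumerate}
\item[(a)] The scheme of isomorphisms between two stable families over the same base is finite over that base.
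\item[(b)] A stable pair over a function field $F/\ol K$ extends, for every sufficiently large finite extension $F'/F$, to a stable family over a smooth projective model of $F'$.
\item[(c)] Let $(X,D)\to B$ be a stable family with integral log canonical general fiber over a smooth projective variety. Then every $(X^n_B,D_n)$ is log canonical, and its log canonical divisor is the sum of the pullback of $K_B$ and of $\sum p_j^*(K_{X/B}+D)$.
\item[(d)] If the family in {\rm(c)} has maximal variation, then $K_{X/B}+D$ is big.
\end{enumerate}
\end{theorem}

Parts (a) and (b) express that the moduli stack of stable pairs is separated and proper \cite{kp,kol}. Part (c) is \cite[Lemma 3.4, Proposition 4.4]{at}, and (d) is \cite[Proposition 2.15]{px}.

\begin{defn}\label{adm}
A stable family $f:(X,D)\to B$ over a smooth quasi-projective $K$-scheme, possibly disconnected, is \textbf{admissible} if:
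\begin{enumerate}
\item[(i)] every geometric fiber $X_b$ is normal and integral of positive dimension, $D_b$ is reduced (possibly zero), and $X_b\setminus D_b$ has canonical singularities;
\item[(ii)] for every field $F\supset K$, a pair over $F$ which is geometrically isomorphic to a fiber is isomorphic to the fiber over a point of $B(F)$.
\end{enumerate}
A \textbf{member over $K$} is a fiber over a point of $B(K)$.
\end{defn}

\begin{example}\label{examples}
The family $y^2=x^3+a_4x+a_6$, with $D$ the zero section, is admissible. So is the Hilbert scheme family of smooth curves of genus $g$ with a reduced divisor $\Delta$ of degree $r>2-2g$, embedded by $|3(K_Y+\Delta)|$.

More generally, any stable family satisfying (i) can be replaced by an admissible one with the same geometric fibers. The $m$-log-canonical embeddings of its fibers form a constructible subset of a Hilbert scheme. Stratify this subset into smooth pieces over which the universal pair is a stable family.
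\end{example}

Call two geometric points of $X^n_B$ \emph{isomorphic} if there is an isomorphism between the two fibers $(X_b,D_b)$ carrying one $n$-tuple to the other. By Theorem \ref{known}(a), this relation is closed in $X^n_B\times X^n_B$, for every $n\ge0$.

\subsection{Local heights}
Let $Z$ be a closed subscheme of a projective $K$-scheme $V$, cut out by forms $\phi_i$ with coefficients in $\calO_K$. For a finite place $v$ and a point $P\in V(K_v)$ written in primitive coordinates, put
\[ \lambda_v(Z,P)=\min_i v(\phi_i(P))\in\Z_{\ge0}\cup\{\infty\}. \]
The phrase \emph{for almost all $v$} always refers to a finite exceptional set which depends on the fixed geometric data, and not on the points or on the member of the family.

For almost all $v$, the function $\lambda_v$ is independent of the choices and compatible with pullback, and it turns products of ideals into sums and sums of ideals into minima \cite{sil}. By the Nullstellensatz, if $Z\subset\bigcup Z_i$ as sets, then there is a constant $C$ such that
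\begin{equation}\label{null}
\lambda_v(Z,\cdot)\le C\sum_i\lambda_v(Z_i,\cdot)\qquad\text{for almost all }v.
\end{equation}
Heights are taken relative to $K$. Thus $\sum_v\lambda_v(A,P)\log\mathrm Nv\le h_A(P)+O(1)$ for an effective Cartier divisor $A$ and $P\notin A$.

\begin{lemma}\label{separate}
Let $E_1,E_2$ be effective Cartier divisors on a projective variety $W$. Suppose that $\calO(-E_1)+\calO(-E_2)=\calO(-G)$ for a Cartier divisor $G$. For almost all $v$, every $w\in W(K)$ outside $E_1\cup E_2$ with $\lambda_v(E_1,w)\le\lambda_v(E_2,w)$ satisfies $\lambda_v(E_1-G,w)=0$.
\end{lemma}

\begin{proof}
The effective divisors $E_1-G$ and $E_2-G$ are disjoint. So the smaller of their two local heights is zero.
\end{proof}

\subsection{Minimal models}
From now on fix an admissible family. Fix also a morphism of projective closures $f:\ol X\to\ol B$, so that $f^{-1}(B)=X$. Let $\ol D$ be the closure of $D$. For $b\in B(K_v)$ and $x\in(X\setminus D)(K_v)$ put
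\[ \delta_v(b)=\lambda_v(\ol B\setminus B,b),\qquad d_v(x)=\lambda_v(\ol D,x). \]

\begin{defn}\label{minimal}
Let $(Y,\Delta)$ be a member over $K$. Let $\mu_v$ be the minimum of $\delta_v(b)$ over the $b\in B(K_v)$ whose fiber is isomorphic to $(Y,\Delta)$ over $K_v$. The place $v$ is \textbf{good} if $\mu_v=0$, and \textbf{bad} otherwise.

A \textbf{$k$-minimal model outside $S$} is a choice, for each $v\notin S$, of a point $b_v\in B(K_v)$ with $\delta_v(b_v)\le k\mu_v$ and of a $K_v$-isomorphism $\iota_v:(Y,\Delta)\to(X_{b_v},D_{b_v})$. For $P\in(Y\setminus\Delta)(K)$ we then put $d_v(P)=d_v(\iota_vP)$.
\end{defn}

Every member has a $1$-minimal model, and has only finitely many bad places.

\begin{example}\label{weier}
For the Weierstrass family take $\ol B=\PP^2$, with coordinates $[a_4:a_6:c]$ and boundary $c(4a_4^3+27a_6^2c)=0$, and take $\ol X\subset\PP^2\times\ol B$. For a $v$-integral equation, $\delta_v=v(4a_4^3+27a_6^2)$ and $d_v(P)=\max(0,-v(x(P))/2)$.

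Let $v\nmid6$, and let $\nu$ be the valuation of the usual minimal discriminant of $E$. Clearly $\mu_v\le\nu$. If $\mu_v=0$, then $E$ has good reduction and $\nu=0$. The formula $j=1728\cdot4a_4^3/(4a_4^3+27a_6^2c)$ gives $-v(j)\le\mu_v$, and the table of reduction types gives $\nu\le\max(0,-v(j))+10$. Hence $\mu_v\le\nu\le11\mu_v$. So, away from $6$, the good places are the usual ones and minimal Weierstrass equations are $11$-minimal.
\end{example}

\section{Positivity of the relative log canonical sheaf}

In this section and the next, $Z\subset B$ is a geometrically integral locally closed subvariety.

\subsection{Moduli of pointed fibers}
Let $\Omega\supset K$ be an algebraically closed field of infinite transcendence degree. Let $b\in Z(\Omega)$ be generic, and let $x_1,x_2,\dots$ be independent generic points of $X_b$. The isomorphism class of $(x_1,\dots,x_n)$ is a closed subset of $(X^n_B)_\Omega$. Let $F_n\supset K$ be its smallest field of definition. For $n=0$ we use the class of $b$.

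An element $\gamma\in\Aut(\Omega/K)$ fixes $F_n$ if and only if $(\gamma x_1,\dots,\gamma x_n)$ is isomorphic to $(x_1,\dots,x_n)$. In particular $F_0\subset F_n\subset K(X^n_Z)$, so $F_n$ is the function field of a geometrically integral variety. Replacing $x_1$ by $x_j$ gives a copy $F_1^{(j)}\subset F_n$ of $F_1$.

\begin{lemma}\label{moduli}
There are smooth projective models $V$ of $F_1$ and $W$ of $F_n$, with $V$ independent of $n$, and morphisms
\[ g:V\to\ol X,\qquad q_j:W\to V,\qquad g_{ji}:W\to\ol X\qquad(1\le i,j\le n), \]
such that $g_{jj}=gq_j$ and $fg_{ji}=fgq_j$, with the following property. Let $\psi:X^n_Z\dashrightarrow W$ be the natural map. For all $x$ in a dense open subset of $X^n_Z$ and all $j$, the tuple $(g_{j1}\psi(x),\dots,g_{jn}\psi(x))$ lies in $X^n_B$ and is isomorphic to $x$ over the residue field of $x$.
\end{lemma}

\begin{proof}
The group $\Aut(X_b,D_b)$ is finite and $x_1$ is generic, so $(X_b,D_b,x_1)$ has no nontrivial automorphism. The class of $x_1$ has a point over a finite Galois extension of $F_1$. The isomorphisms between the conjugates of this point are unique, so they form a descent datum. It is effective because the log canonical divisor is ample. By Definition \ref{adm}(ii), the class of $x_1$ therefore contains a point $y_1\in X(F_1)$. This point defines $g$.

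Let $\varphi$ be the unique isomorphism of pairs with $\varphi(x_1)=y_1$, and put $y_i=\varphi(x_i)$. If $\gamma$ fixes $F_n$, then $(y_1,\gamma y_2,\dots,\gamma y_n)$ is isomorphic to $(y_1,\dots,y_n)$. The isomorphism fixes $y_1$, so it is the identity. Hence $y_i\in X(F_n)$, and these points define the $g_{1i}$.

The inclusion $F_1^{(j)}\subset F_n$ defines $q_j$, and the same construction starting from $x_j$ defines the $g_{ji}$. Choose models on which all these maps are morphisms. By uniqueness $\varphi$ is defined over $K(x_1)$, so it spreads out over a dense open subset of $X^n_Z$, and likewise for the other indices $j$.
\end{proof}

After blowing up $W$ we may assume that, for each $j$, the product over $i$ of the ideals of the subschemes $g_{ji}^{-1}(\ol D)$ is invertible. Let $D^{(j)}$ be the corresponding effective divisor. By a \emph{model} of $F_n$ we now mean any smooth projective model dominating this one, with the induced maps and divisors.

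\subsection{A Galois cover of maximal variation}
Until the end of Section 4 we work over $\ol K$, and write $F_n$ for $F_n\ol K$.

Choose a point $t$ in the class of $b$ which is algebraic over $F_0$. Let $F_0'/F_0$ be a finite Galois extension over which $t$, and all the isomorphisms between conjugates of $(X_t,D_t)$, are defined. By Theorem \ref{known}(b) we may assume that $(X_t,D_t)$ extends to a stable family
\[ (X',D')\to B' \]
over a smooth projective model $B'$ of $F_0'$. This family has maximal variation, because $F_0'$ is algebraic over the field of moduli $F_0$. So $L=K_{X'/B'}+D'$ is big. We allow $B'$ to be a point.

Choose an isomorphism $(X_b,D_b)\to(X_t,D_t)$. It is defined over the algebraic closure of $K(b)$, so the images $x_i'$ of the $x_i$ are independent generic points. Thus
\[ F_n'=F_0'(x_1',\dots,x_n') \]
is the function field of $(X')^n_{B'}$, and it contains $F_n$. If $mL$ is Cartier, we view $H^0(X',mL)$ as a subspace of $\omega_{F_1/F_0}^{\otimes m}\otimes_{F_1}F_1'$.

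\begin{lemma}\label{galois}
The extension $F_1'/F_1$ is finite and Galois, and its group $G$ preserves $H^0(X',mL)$. For every $j\le n$, the field $F_n'$ is the compositum of $F_n$ and $F_0'(x_j')$.
\end{lemma}

\begin{proof}
Let $\gamma\in\Aut(\Omega/F_1)$. It preserves $F_0'$, and $\gamma x_1'$ is the image of $x_1'$ under one of the finitely many isomorphisms $(X_t,D_t)\to(X_{\gamma t},D_{\gamma t})$. These are defined over $F_0'$. So $F_1'/F_1$ is finite and normal.

This also shows that an element of $G$ is an isomorphism of generic fibers covering a birational self-map of $B'$. Resolve the self-map by two birational morphisms $B''\to B'$, with $B''$ smooth. The two pullbacks of $(X',D')$ are stable families over $B''$. By Theorem \ref{known}(a) and the normality of $B''$, the isomorphism between their generic fibers extends over $B''$. Since $X'\to B'$ is flat, neither pullback changes $H^0(X',mL)$. Hence $G$ preserves this space.

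Finally, suppose that $\gamma$ fixes $F_n$ and $F_0'(x_j')$. Then $(\gamma x_i')_i$ is isomorphic to $(x_i')_i$ by an automorphism fixing $x_j'$. This automorphism is the identity, so $\gamma$ fixes $F_n'$.
\end{proof}

It follows that $F_n$ is finite over the compositum of the fields $F_1^{(j)}$. So $(q_1,\dots,q_n):W\to V^n$ is generically finite onto its image.

\subsection{An invariant section}
Fix $0\ne\tau\in\omega_{F_0/\ol K}$, and let $\dv\tau$ be its divisor on $B'$. Choose a dense open set $B^\circ\subset B'$, disjoint from $\dv\tau$, over which $X'\setminus D'$ has a resolution that is smooth over $B^\circ$ and has effective relative canonical divisor. This is possible by generic smoothness and Definition \ref{adm}(i).

Next choose a dense open set $V^\circ\subset V$ so small that its normalization $X^\circ$ in $F_1'$ has the following properties.
\begin{enumerate}
\item[(V1)] The map $X^\circ\to V^\circ$ is \'etale, and $X^\circ$ is an open subset of $X'$ lying over $B^\circ$.
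\item[(V2)] We have $g(V^\circ)\subset X\setminus D$. The pullbacks to $X^\circ$ of $(X,D)$, by $fg$, and of $(X',D')$ are isomorphic, by an isomorphism which sends $y_1$ to $x_1'$.
\end{enumerate}
Both properties hold at the generic point, and $X^\circ\to V^\circ$ is finite, so such a set exists. Let $A$ be an ample effective divisor on $V$, defined over $K$, which contains $V\setminus V^\circ$.

For a real valuation $u$ of $F_1'/\ol K$, possibly trivial, and a Cartier divisor $\Gamma$ on $X'$, $B'$ or $V$, write $u(\Gamma)$ for the value of $u$ on a local equation of $\Gamma$ at the center of $u$.

\begin{prop}\label{section}
There are positive integers $m$ and $c_0$, with $mL$ Cartier, and a nonzero $s\in\omega_{F_1/F_0}^{\otimes m}$ such that, for all $u$,
\[ u(\dv s)\ge u(A),\qquad u(\dv\tau)\ge-c_0\,u(A). \]
Here $\dv s$ is the divisor of $s$ as a section of $mL$.
\end{prop}

\begin{proof}
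Let $X''$ be a smooth projective model of $F_1'$ which maps to both $X'$ and $V$, and pull all divisors back to $X''$. By (V1), the part of $X''$ over $V^\circ$ maps to $B^\circ$. So $\dv\tau$ is supported on $A$, and $\dv\tau\ge-c_0A$ for some $c_0$.

Since $L$ is big, Kodaira's lemma gives a nonzero $s_0\in H^0(X',m_0L)$ with $\dv s_0\ge A$ on $X''$. Put $s=\prod_{\gamma\in G}\gamma s_0$ and $m=m_0\#G$. Then $s$ is $G$-invariant, so it is defined over $F_1$. All its factors are regular sections by Lemma \ref{galois}, so $\dv s\ge A$.
\end{proof}

Note that $A$, $m$ and $c_0$ do not depend on $n$.

\section{Singularities}

We now multiply together $n$ copies of $s$ and estimate the poles of the resulting form along an arbitrary divisor.

\begin{lemma}\label{canonical}
Over $B^\circ$, the variety $(X')^n_{B'}\setminus D_n'$ has canonical singularities.
\end{lemma}

\begin{proof}
It is normal by Theorem \ref{known}(c). The $n$th fibered power of the resolution chosen above is smooth over $B^\circ$, so it is a resolution of this variety. Its relative canonical divisor is the sum of the pullbacks of the relative canonical divisors of the factors, which are effective.
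\end{proof}

On a model $W$ of $F_n$, put $A_j=q_j^*A$.

\begin{defn}
A prime divisor on $W$ is \textbf{essential} if, for some $j$, it is a component of $D^{(j)}$ and not a component of $A_j$.
\end{defn}

\begin{theorem}\label{fpt}
Let $n\ge2m(c_0+1)$, let $W$ be any model of $F_n$, and let $\Sigma$ be a reduced divisor on $W$ containing all the essential divisors. Then
\[ K_W+\Sigma-\frac1{2m}\sum_{j=1}^nA_j \]
is $\Q$-linearly equivalent to an effective divisor. In particular $K_W+\Sigma$ is big.
\end{theorem}

\begin{proof}
The fields $F_1^{(j)}$ are algebraically independent over $F_0$, and $F_n$ is finite over their compositum. Hence
\[ \sigma=\tau^{\otimes m}\otimes q_1^*s\otimes\cdots\otimes q_n^*s \]
is a nonzero rational $m$-canonical form on $W$. Consider it as a rational section of $m$ times the log canonical divisor of $((X')^n_{B'},D_n')$. By Theorem \ref{known}(c), its divisor there is $m\dv\tau+\sum_jp_j^*\dv s$.

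Let $E\subset W$ be a prime divisor. Put $\alpha_j=\ord_E(A_j)$ and $\alpha=\min_j\alpha_j$. Choose a prime divisor $E'$ of $F_n'$ over $E$, with ramification index $r$. Let $a(E')\ge0$ be its log discrepancy with respect to $((X')^n_{B'},D_n')$. Apply Proposition \ref{section} to the restriction of $\frac1r\ord_{E'}$ to each of the fields $F_0'(x_j')$. Together with \eqref{hurwitz} and \eqref{discrep}, this gives
\begin{equation}\label{key}
\frac{\ord_E(\sigma)}m+1\ \ge\ \frac{a(E')}r+\frac1m\sum_j\alpha_j-c_0\alpha.
\end{equation}
We claim that $\frac1m\ord_E(\sigma)+\ord_E(\Sigma)\ge\frac1{2m}\sum_j\alpha_j$. By \eqref{key} it suffices to show that
\begin{equation}\label{goal}
\frac{a(E')}r+\Big(\frac n{2m}-c_0\Big)\alpha+\ord_E(\Sigma)\ \ge\ 1.
\end{equation}
All three terms are nonnegative. If $\alpha\ge1$, then the second is at least $1$, by the choice of $n$. If $E$ is essential, then the third equals $1$.

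In the remaining case there is an index $j$ with $\alpha_j=0$, and $E$ is not a component of $D^{(j)}$. The generic point of $E$ then lies in $q_j^{-1}(V^\circ)$. By Lemma \ref{galois} and (V1), the field $F_n'$ is the function field of a component $W'$ of the finite \'etale cover
\[ q_j^{-1}(V^\circ)\times_{V^\circ}X^\circ\longrightarrow q_j^{-1}(V^\circ). \]
So $r=1$, and $E'$ is a divisor on $W'$. By (V2), the maps $g_{j1},\dots,g_{jn}$ induce a morphism $W'\to(X')^n_{B'}$ with image over $B^\circ$. It is the birational map given by $(x_1',\dots,x_n')$, because isomorphisms of generically pointed fibers are unique. No $g_{ji}$ maps $E$ into $\ol D$, so the generic point of $E'$ maps to the complement of $D_n'$. Lemma \ref{canonical} gives $a(E')\ge1$.

This proves \eqref{goal} for every $E$, and hence the first assertion. The divisor $\sum A_j$ is big, since $A$ is ample and $W\to V^n$ is generically finite onto its image.
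\end{proof}

\section{Proof of Theorems \ref{ell}, \ref{mainlv} and \ref{mainvojta} -- Reduction to integral points on one variety}

We return to the ground field $K$. We begin with the standard induction on the base, in the form used in \cite{chm,has}.

\begin{lemma}\label{induction}
For each $b\in B(K)$, let a collection of subsets $\calP\subset X_b(K)$ be given. Suppose that for every geometrically integral locally closed $Z\subset B$ there is an $n$ such that the union of all the sets $\calP^n$ over $Z(K)$ is not dense in $X^n_Z$. Then there is an $e$ such that each $\calP$ lies on a divisor in $|e(K_{X_b}+D_b)|$.
\end{lemma}

\begin{proof}
We may always replace $e$ by a multiple. By Noetherian induction, it suffices to treat the points of some dense open subset of each integral $Z\subset B$. We may assume that $Z$ is smooth and affine. We may also assume that it is geometrically integral, since otherwise $Z(K)$ is empty.

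For suitable $e$, the ample line bundle $\sum p_j^*\,e(K_{X/B}+D)$ on $X^n_Z$ has a nonzero section vanishing on all the sets $\calP^n$. After shrinking $Z$, this section is nonzero on every fiber. So the $n$th tensor power of the evaluation map from $H^0(X_b,e(K_{X_b}+D_b))$ to the values on $\calP$ is not injective. Hence the evaluation map itself is not injective.
\end{proof}

Next we compare denominators on different models.

\begin{lemma}\label{compare}
There is a constant $C$ such that the following holds for almost all $v$. If $x,x'\in(X\setminus D)(K_v)$ are isomorphic, then
\[ d_v(x')\le C\big(d_v(x)+\delta_v(f(x))+\delta_v(f(x'))\big). \]
\end{lemma}

\begin{proof}
The isomorphism relation $R$ is closed in $X\times X$, and on $R$ one coordinate lies in $D$ if and only if the other does. Consider a point of the closure of $R$ in $\ol X\times\ol X$ with second coordinate in $\ol D$. Either its first coordinate is in $\ol D$, or one of its coordinates lies over $\ol B\setminus B$. Now apply \eqref{null}.
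\end{proof}

Fix $Z$, and let $V$, $A$, $m$, $c_0$ be as in Section 3. Fix $n\ge2m(c_0+1)$ and a model $W$ of $F_n$. Let $U\subset X^n_Z$ be the open set of Lemma \ref{moduli}, shrunk so that on $U$ no coordinate lies in $D$ and no $q_j\psi$ takes a value in $A$.

\begin{prop}\label{local}
There is a constant $C$ such that the following holds for almost all $v$. Let $(Y,\Delta)$ be the fiber over a point of $Z(K)$, with a $k$-minimal model outside $S$. Let $(P_1,\dots,P_n)\in U(K)$ lie over that point, and let $w$ be its image in $W(K)$. Then for every $j$,
\begin{align}
\mu_v+d_v(P_j)&\le C\lambda_v(A_j,w),\label{one}\\
\lambda_v(D^{(j)},w)&\le C\Big(\lambda_v(A_j,w)+\sum_id_v(P_i)\Big).\label{two}
\end{align}
\end{prop}

\begin{proof}
Put $y_i=g_{ji}(w)$ and $b'=f(y_j)$. Since $y_j=g(q_j(w))$ and $g(V\setminus A)\subset X\setminus D$, inequality \eqref{null} gives
\[ d_v(y_j)+\delta_v(b')\le C_1\lambda_v(A_j,w). \]
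The fiber over $b'$ is isomorphic to $(Y,\Delta)$ over $K$. Therefore $\mu_v\le\delta_v(b')$ and $\delta_v(b_v)\le k\delta_v(b')$.

For each $i$, the points $\iota_vP_i$ and $y_i$ are isomorphic. Lemma \ref{compare} bounds $d_v(P_j)$ in terms of $d_v(y_j)$ and $\delta_v(b')$, which gives \eqref{one}. It also bounds $d_v(y_i)$ in terms of $d_v(P_i)$ and $\delta_v(b')$. Since $\lambda_v(D^{(j)},w)=\sum_id_v(y_i)$, this gives \eqref{two}.
\end{proof}

Given an integer $c>0$, we construct a pair $(W_c,\Sigma_c)$. Let $W_c\to W$ be a resolution on which, for every $j$,
\[ \calO(-D^{(j)})+\calO(-cA_j)=\calO(-G_j) \]
is invertible, and on which $\sum_jD^{(j)}$ has simple normal crossings support. Let $\Sigma_c$ be the support of $\sum_j(D^{(j)}-G_j)$. As $G_j\le cA_j$, the divisor $\Sigma_c$ contains every essential divisor of $W_c$. So Theorem \ref{fpt} applies to $(W_c,\Sigma_c)$, for every $c$ and with the same $n$.

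Shrink $U$ so that it maps to $W_c$. By Lemma \ref{separate}, for almost all $v$ and all $w$ in the image of $U(K)$,
\begin{equation}\label{integral}
\lambda_v(D^{(j)},w)\le c\,\lambda_v(A_j,w)\ \text{ for all }j
\quad\Longrightarrow\quad\lambda_v(\Sigma_c,w)=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainlv}]
We verify the hypothesis of Lemma \ref{induction} for the sets $\calP$ which satisfy \eqref{comparable} on some $k$-minimal model. Let $(P_1,\dots,P_n)\in\calP^n\cap U$ have image $w$. By \eqref{comparable} and \eqref{one}, for almost all $v$ and every $j$,
\[ \sum_id_v(P_i)\le nk\big(d_v(P_j)+\mu_v\big)\le nkC\,\lambda_v(A_j,w). \]
By \eqref{two}, the left side of \eqref{integral} holds for any integer $c\ge C(1+nkC)$. This constant depends neither on the member nor on $\calP$.

Hence all these points $w$ are integral on $W_c\setminus\Sigma_c$ outside one finite set of places. The divisor $K_{W_c}+\Sigma_c$ is big by Theorem \ref{fpt}, so by Conjecture \ref{lv} they are not dense in $W_c$. Since $U\to W_c$ is dominant, the union of the sets $\calP^n$ is not dense in $X^n_Z$.
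\end{proof}

For Theorem \ref{mainvojta} we need a truncated form of Conjecture \ref{vojta}, in which the constant does not matter. The idea of obtaining truncated inequalities from rational points on auxiliary varieties is due to Vojta \cite{vojtaabc}. We include a proof of the version we use. Put
\[ N^{(1)}(\Sigma,w)=\wt\{v:\lambda_v(\Sigma,w)>0\}. \]

\begin{lemma}\label{truncated}
Assume Conjecture \ref{vojta}. Let $\Sigma$ be a simple normal crossings divisor on a smooth projective variety $W$, let $H$ be ample, and let $\eta>0$. For $w\in W(K)$ outside a proper closed subset,
\[ h_{K_W+\Sigma}(w)\le2N^{(1)}(\Sigma,w)+\eta\,h_H(w)+O(1). \]
\end{lemma}

\begin{proof}
Fix an integer $r>0$. By Minkowski's theorem there is a nonzero $y\in\calO_K$ with $rv(y)\ge\lambda_v(\Sigma,w)$ for all finite $v$, and with
\[ h(y)\le\sum_v\lceil\lambda_v(\Sigma,w)/r\rceil\log\mathrm Nv+O(1)\le N^{(1)}(\Sigma,w)+\tfrac1rh_\Sigma(w)+O(1). \]
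In particular $h(y)\le h_\Sigma(w)+O(1)$.

Let $\Gamma=W\times\{0\}\subset W\times\PP^1$. Let $\pi:W^+\to W\times\PP^1$ be a log resolution of the ideal $\calO(-\Sigma)+\calO(-r\Gamma)$ which is an isomorphism outside $\Sigma\cap\Gamma$, and on which the strict transform $\Sigma^+$ of $\Sigma$ has simple normal crossings. The pair $(W\times\PP^1,\Sigma+\Gamma)$ is log canonical, and every exceptional divisor $E$ has $\ord_E(\Gamma)\ge1$. So the coefficient of $E$ in the relative canonical divisor of $\pi$ is at least $\ord_E(\Sigma)$. This means that
\[ K_{W^+}+\Sigma^+\ge\pi^*(K_W+\Sigma+K_{\PP^1}). \]
By Lemma \ref{separate}, the point $(w,y)$ is integral with respect to $\Sigma^+$ outside a fixed finite set of places. Conjecture \ref{vojta} on $W^+$ therefore gives, for any $\eta'>0$,
\[ h_{K_W+\Sigma}(w)-2h(y)\le\eta'\big(h_H(w)+h(y)\big)+O(1), \]
provided that $(w,y)$ avoids a proper closed subset $\Theta$ of $W\times\PP^1$.

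Outside a proper closed subset of $W$, the fibers of $\Theta$ have at most $d$ points, for some $d$. One of $y,2y,\dots,(d+1)y$ then avoids $\Theta$, and it has the same properties as $y$. Take $r$ large and $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainvojta}]
(1) We apply Lemma \ref{induction} to the sets $\calP$ in the statement, for all $T$ and all $k$-minimal models. Given $Z$, take $n\ge2m(c_0+1)$ with $n\ge8m/\epsilon$. Take an integer $c\ge C$, where $C$ is the constant of Proposition \ref{local}. Let $(P_1,\dots,P_n)\in\calP^n\cap U$ have image $w\in W_c(K)$, and let $T_0$ be the set of bad places of the member.

If $v\notin S\cup T\cup T_0$, then every $d_v(P_i)$ is zero. So \eqref{two} and \eqref{integral} give
\[ N^{(1)}(\Sigma_c,w)\le\wt(T)+\wt(T_0)+O(1). \]
By \eqref{one}, we have $\lambda_v(A_j,w)\ge1$ for all $v$ in the disjoint union $T_0\cup\Den(P_j)$, apart from a fixed finite set. Hence, for every $j$,
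\[ \wt(T)+\wt(T_0)\le\epsilon^{-1}\big(\wt(\Den(P_j))+\wt(T_0)\big)\le\epsilon^{-1}h_{A_j}(w)+O(1). \]
Put $M=\sum_jA_j$. Averaging over $j$ gives
\[ 2N^{(1)}(\Sigma_c,w)\le\frac2{\epsilon n}h_M(w)+O(1)\le\frac1{4m}h_M(w)+O(1). \]
On the other hand, Theorem \ref{fpt} gives $h_{K_{W_c}+\Sigma_c}\ge\frac1{2m}h_M-O(1)$ outside a proper closed subset. By Lemma \ref{truncated},
\[ \frac1{4m}h_M(w)\le\eta\,h_H(w)+O(1) \]
outside a proper closed subset, for a fixed ample $H$. Since $M$ is big, for small $\eta$ this bounds $h_H(w)$ outside a further proper closed subset. None of the implied constants depends on the member or on $T$. By Northcott's theorem the points $w$ are not dense, as required.

(2) Let $t=\#T$, and fix an integer $\ell>0$. Order $T$ by increasing norm, and cut it into $\lceil t/\ell\rceil$ consecutive blocks of at most $\ell$ places. For a nonempty subset $I\subset T$, let $T_I\supset I$ consist of the places which lie in a block meeting $I$ and come no later than the last element of $I$.

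In the last block meeting $I$, every element of $T_I$ has norm at most that of the last element of $I$. In any other block meeting $I$, every element has norm at most that of an element of $I$ in the next such block. Hence $\wt(T_I)\le2\ell\wt(I)$. Put $T_\emptyset=\emptyset$. There are at most $1+t\,2^{\lceil t/\ell\rceil}$ different sets $T_I$.

Apply (1), with $1/(2\ell)$ in place of $\epsilon$, to each of these sets, and add up the resulting divisors. The sum contains every point with $\Den(P)\subset T$. It remains to choose $\ell$ with $2^{1/\ell}<1+\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ell}]
Use the Weierstrass family with $k=11$, as in Example \ref{weier}. For (1), enlarge $S$ by the places above $6$. Outside $S$, a minimal equation can be put in short form without changing the denominators of points, and points with the same denominator satisfy \eqref{comparable}. For (2), let $S$ consist of the archimedean places and those above $6$. On an elliptic curve a divisor in $|e(K_Y+\Delta)|$ has degree $e$. So the two assertions follow from Theorem \ref{mainlv} and Theorem \ref{mainvojta}(2).
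\end{proof}

\begin{remark}
Theorem \ref{mainlv} has content even for a single pair. Let $\Phi\in\Z[x,y]$ be a fixed cubic form with nonzero discriminant, such as $x^3+y^3$. The coprime solutions of $\Phi(x,y)=h$, with $h\neq0$, are points of $\PP^1\setminus\{\Phi=0\}$ with the same denominator $h$. So Conjecture \ref{lv} bounds their number in terms of $\Phi$ alone.
\end{remark}

\end{document}
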